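# Pinched Ricci curvature and the Hitchin–Thorpe inequality on simply connected four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to homeomorphism, the simply connected four-manifolds which carry a metric with positive scalar curvature and positive $\sigma_2$-curvature. The only obstructions are the strict Hitchin–Thorpe inequality and the vanishing theorem of Lichnerowicz. When they are absent, the eigenvalues of the Ricci tensor can be made positive and as closely pinched as one likes.

## Introduction

A closed surface admits a metric of positive curvature exactly when the Gauss–Bonnet formula allows it to. In this paper we prove a statement of the same kind in dimension four.

Let $(M^4,g)$ be closed and oriented, with Weyl tensor $W$, scalar curvature $R$, trace-free Ricci tensor $E$ and Schouten tensor $A=\mathrm{Ric}-\frac16Rg$. The role of the Gauss curvature is played by
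$$\sigma_2(A)=\tfrac1{24}R^2-\tfrac12|E|^2. \tag{0.1}$$
It is related to the Euler characteristic and the signature by
$$2\pi^2(2\chi\pm3\tau)=\tfrac14\int|W^\pm|^2\,dv+\tfrac12\int\sigma_2(A)\,dv. \tag{0.2}$$
If $\int\sigma_2(A)\,dv>0$, as happens for a positive Einstein metric, then $M$ satisfies the strict Hitchin–Thorpe inequality
$$2\chi>3|\tau|. \tag{0.3}$$

Chang, Gursky and Yang [CGY] proved that a conformal class with Yamabe constant $Y>0$ and $\int\sigma_2(A)\,dv>0$ contains a metric with $R>0$ and $\sigma_2(A)>0$. Such a metric has positive Ricci curvature, pinched by $|E|<R/\sqrt{12}$. They went on to ask which manifolds satisfy these hypotheses [CGY, §8]. In the simply connected case the candidates are, up to homeomorphism,
$$k(S^2\times S^2)\qquad\text{and}\qquad M_{p,q}=p\,\mathbb{CP}^2\,\#\,q\,\overline{\mathbb{CP}}{}^2 .$$
All of them admit positive Ricci curvature [ShY]. If we choose the orientation so that $q\ge p$, then (0.3) reads $q\le 5p+3$. Whether every such topological type occurs was left open.

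For a long time only finitely many examples were known. Recently Ozuch [Oz-2], Li–Sun [LS], Broder–Lafuente [BL] and Chu–Stern [ChS] found positive Einstein metrics on every $k(S^2\times S^2)$. Li and Sun also showed that $M_{p,q}$, $q\ge p$, has a toric Einstein metric if and only if $q\le 2p+1$. Beyond this line, the only examples we know in the literature are the del Pezzo surfaces $M_{1,q}$ with $4\le q\le8$ [TY], and $M_{0,2}$, $M_{0,3}$ [LNN].

We show that the whole range occurs, with an arbitrarily small pinching constant.

**Theorem A.** *Let $M$ be $k(S^2\times S^2)$, or a manifold $M_{p,q}$ satisfying* (0.3), *with its standard smooth structure. There is $c_0>0$ such that, for every $\varepsilon>0$ and $1\le s<\infty$, $M$ carries a smooth metric with*
$$|E|<\varepsilon R,\qquad \mathrm{Ric}>(3-\varepsilon)g,\qquad \|\mathrm{Ric}-3g\|_{L^s}<\varepsilon,\qquad \mathrm{vol}>c_0. \tag{0.4}$$

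**Corollary B.** *For a closed simply connected smooth four-manifold $M$, the following are equivalent.*

(i) *$M$ is homeomorphic to a manifold which has a conformal class with $Y>0$ and $\int\sigma_2(A)\,dv>0$.*

(ii) *$M$ is homeomorphic to a manifold which has a metric with $R>0$ and $\sigma_2(A)>0$.*

(iii) *$M$ is homeomorphic to a manifold which has, for every $\varepsilon>0$, a metric with $|E|<\varepsilon R$.*

(iv) *$2\chi(M)>3|\tau(M)|$, and $\tau(M)=0$ if $M$ is spin.*

It also follows that the best pinching constant takes only two values.

**Corollary C.** *The infimum of $\max(|E|/R)$, over all metrics of positive scalar curvature on $M_{p,q}$, is $0$ if $2\chi>3|\tau|$, and is $1/\sqrt{12}$ otherwise.*

Thus no pinching condition $|E|<\varepsilon R$ can improve the Hitchin–Thorpe inequality. We do not claim that these manifolds admit Einstein metrics. The scalar curvature of our metrics is large on a set of very small volume.

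The proof starts from an Einstein orbifold and removes its singular points by attaching Ricci-flat ALE spaces. Such gluings were used by Anderson [An] to produce positive Ricci curvature, and by Ozuch [Oz-1] to produce metrics which are nearly Einstein in $L^s$. Biquard [Bi] and Ozuch [Oz-1] showed that in general they cannot be corrected to Einstein metrics. After the background material of Section 1, we show in Section 2 that pointwise pinching can nevertheless be preserved. The ALE space may have either orientation, and may have singular points of its own, so the operation can be iterated.

For toric orbifolds this reduces the problem to one about lattice polygons (Section 3). The main difficulty is to make $p$ large while $2\chi+3\tau$ stays as small as $1$. In Section 4 we do this with a polygon inscribed in two parabolas, together with a tower of ALE spaces of alternating orientations. The resulting manifolds are identified in Section 5. Section 6 completes the proofs and gives examples.

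## 1. Background

Our orbifolds are oriented and four-dimensional, and their singular points are isolated. We call a compact orbifold *almost Einstein* if it satisfies the conclusion of Theorem A. A positive Einstein orbifold is almost Einstein.

**a. Gibbons–Hawking spaces** [GH]. Take finitely many distinct centres $P_i\in\mathbb R^3$ and positive integers $\ell_i$. Put $r_i=|x-P_i|$, $\mu_i=\ell_i/2$, and
$$V=\sum\frac{\mu_i}{r_i},\qquad h=V\,|dx|^2+V^{-1}\theta^2,\qquad d\theta=*dV. \tag{1.1}$$
Here $\theta$ is a connection on a circle bundle over $\mathbb R^3\setminus\{P_i\}$. Adding one point over each centre gives a complete hyperkähler orbifold $\tilde Y$, on which the functions $r_i$ are smooth.

A *planar instanton* is a quotient $Y=\tilde Y/G$, where the centres lie in a plane and $G$ is a finite group of orientation-preserving isometries acting freely off a finite set. It is ALE of order four. That is, its end has coordinates in some $\mathbb R^4/\Gamma$ in which $\partial^j(h-g_{\rm eucl})=O(\rho_Y^{-4-j})$. Here $\rho_Y\ge1$ is a smooth function on $Y$ which equals the Euclidean radius far out. We have $|\nabla^jr_i|\le C_j\rho_Y^{2-j}$.

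If the centres lie on a line, then a two-torus acts isometrically on $\tilde Y$. The orbit space is a half-plane. In a suitable basis, the isotropy circles along its boundary are generated by
$$(0,1),\quad(\ell_1,1),\quad(\ell_1+\ell_2,1),\quad\dots \tag{1.2}$$

**b. Toric orbifolds.** A *cycle* is a cyclic sequence $Z=(v_1,\dots,v_N)$, $N\ge2$, of primitive vectors in $\mathbb Z^2$. Each vector is taken up to sign, and consecutive vectors are linearly independent. An ordered pair of consecutive vectors is a *corner*.

The orbifold $X(Z)$ is obtained from $D^2\times T^2$ by dividing $\partial D^2$ into $N$ arcs and collapsing the circle $v_j$ over the $j$-th arc. It has $b_1=0$ and $b_2=N-2$. A corner $(v,v')$ gives a fixed point whose orbifold group has order $|\det(v,v')|$. We choose the orientation so that the counterclockwise fan of a complex toric surface gives the complex orientation.

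We need two known results. The first is due to Calderbank and Singer [CS, Theorem B]. The metrics in it are quaternion Kähler quotients of the kind studied in [BGMR].

**Theorem 1.1.** *Suppose that $v_1,\dots,v_N,-v_1,\dots,-v_N$ are, in order, the vertices of a strictly convex polygon. Then $X(Z)$ has a torus-invariant Einstein metric of positive scalar curvature.*

In [CS] convexity is expressed as $\Delta_{j-1,j+1}<\Delta_{j-1,j}+\Delta_{j,j+1}$, where $\Delta_{i,j}=\det(v_i,v_j)$ and the order is counterclockwise. The $v_j$ are assumed there to span the lattice. The general case follows by working in the lattice they span and dividing by a finite subgroup of the torus.

The second result is due to Orlik and Raymond [OR].

**Theorem 1.2.** *If every corner has determinant $\pm1$, then $X(Z)$ is diffeomorphic to a connected sum of copies of $S^4$, $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$. Its second homology is generated by the spheres over the arcs, which have self-intersections $\pm\det(v_{j-1},v_{j+1})$.*

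We call such a connected sum *standard*. Since $\mathbb{CP}^2\#(S^2\times S^2)\cong M_{2,1}$, a standard manifold which is not spin is diffeomorphic to $M_{b^+,b^-}$.

**c. T-corners.** For a primitive vector $u$, define the *twist* $T_u\in SL_2(\mathbb Z)$ by
$$T_uv=v+\det(v,u)\,u .$$
A corner $(v,v')$ is a *T-corner* of *weight* $d\ge1$ if $v'=\pm T_u^dv$ for some $u$. Its *height* is $n=|\det(v,u)|$. A corner of determinant $\pm1$ is a T-corner of weight and height one.

A T-corner of weight one and height $n\ge2$ is a Wahl singularity $\frac1{n^2}(1,na-1)$. Its Milnor fibre is a rational homology ball, over which every diffeomorphism of the boundary extends (see [Pk]). This ball is also a planar instanton. It is the quotient, by a free action of $\mathbb Z_n$, of the space (1.1) with simple centres at the vertices of a regular $n$-gon [Su].

## 2. Gluing with pinched Ricci curvature

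Let $X$ be a compact orbifold with tangent cone $\mathbb R^4/\Gamma$ at $P$. Let $Y$ be a planar instanton whose asymptotic cone is linearly identified with this cone. We write $X\#_PY$ for the result of replacing a small ball about $P$ by a large compact part of $Y$. No relation is assumed between the orientation of $X$ and the hyperkähler orientation of $\tilde Y$. The main result of this section is:

**Theorem 2.1.** *If $X$ is almost Einstein, then so is $X\#_PY$.*

We first deform $Y$, to first order, towards a positive Einstein metric. For the Eguchi–Hanson space such deformations appear in [Bi]. We write $\mathrm{Ric}'_h$ for the linearization of the Ricci tensor at $h$.

**Lemma 2.2.** *A planar instanton carries a smooth symmetric two-tensor $k$ with*
$$\mathrm{Ric}'_h(k)=h,\qquad |\nabla^jk|\le C\rho_Y^{2-j}\quad(j=0,1,2). \tag{2.1}$$

*Proof.* By averaging over $G$, it suffices to treat $\tilde Y$. We may assume that the centres lie in the plane $x_1=0$. We use the Kähler structure
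$$J\,dx_1=V^{-1}\theta,\qquad J\,dx_2=dx_3,\qquad \omega=dx_1\wedge\theta+V\,dx_2\wedge dx_3,$$
and write $d^c=Jd$ on functions. Let $\Delta_0$ be the Laplacian of $\mathbb R^3$.

Put $f=\sum\mu_ir_i$ (compare the Kähler potentials of [HKLR]). Then $\partial_1f=x_1V$ and $\Delta_0f=2V$. Hence
$$d^cf=x_1\theta+\partial_2f\,dx_3-\partial_3f\,dx_2,\qquad (\partial_2^2+\partial_3^2)f=V-x_1\partial_1V .$$
When we differentiate $d^cf$, the terms containing derivatives of $V$ cancel against $x_1d\theta=x_1{*dV}$. This leaves $dd^cf=\omega$.

Let $r_{ij}=|P_i-P_j|$. From $2r_ir_j\langle\nabla r_i,\nabla r_j\rangle=r_i^2+r_j^2-r_{ij}^2$ we find
$$\Delta_0(r_ir_j)=3\Big(\frac{r_i}{r_j}+\frac{r_j}{r_i}\Big)-\frac{r_{ij}^2}{r_ir_j},\qquad \Delta_0\log(r_i+r_j+r_{ij})=\frac1{r_ir_j}.$$
Define
$$\varphi=-\frac13\sum_{i,j}\mu_i\mu_j\big(r_ir_j+r_{ij}^2\log(r_i+r_j+r_{ij})\big),$$
omitting the logarithm when $i=j$. Then $\varphi$ is smooth on $\tilde Y$, and $|\nabla^j\varphi|\le C_j\rho_Y^{4-j}$. Moreover $\Delta_h\varphi=V^{-1}\Delta_0\varphi=-2f$.

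Let $k$ be the variation of the metric which corresponds to the variation $dd^c\varphi$ of $\omega$. The Ricci form then varies by $-\frac12dd^c\Delta_h\varphi=\omega$. This gives (2.1). ∎

*Proof of Theorem 2.1.* Fix $\varepsilon$ and $s$, and let $g$ satisfy (0.4) on $X$. By compactness it also satisfies (0.4) with some $\varepsilon'<\varepsilon$. By polar decomposition we may take the identification of the two cones to be an isometry, without changing $X\#_PY$.

For small $t>0$, put
$$h_t=t^2h,\qquad k_t=t^4k,\qquad \rho=t\rho_Y .$$
Then $\mathrm{Ric}'_{h_t}(k_t)=h_t$. For a tensor $b$, write $[b]=\sum_{j\le2}\rho^j|\nabla^jb|$, computed with $h_t$. Thus $[k_t]\le C\rho^2$.

We will choose small parameters $\delta$ and $\rho_0$, then $a$, and finally $t$. Constants $C$ are independent of all four. Constants $C'$ may depend on $\delta$ and $\rho_0$.

Using normal coordinates at $P$, identify $\{t^{2/3}\le\rho<2\rho_0\}\subset Y$ with an annulus in $X$. Then $U=\{\rho<2\rho_0\}\subset Y$ becomes an open subset of $X\#_PY$. Let $\zeta$ be a cutoff function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $g_t=g$ outside $U$, and
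$$g_t=h_t+\zeta(t^{-2/3}\rho)\,(g-h_t)\quad\text{on }U.$$
Since $t^4\rho^{-4}\le\rho^2$ on the annulus, we have
$$[g_t-h_t]\le C\rho^2,\qquad |\mathrm{Ric}(g_t)|\le C\quad\text{on }U. \tag{2.2}$$
The metric we want is
$$\tilde g=g_t+a\,\big(1-\zeta(\rho/\rho_0)\big)\,\rho^{-\delta}k_t .$$
Note that $|\tilde g-g_t|\le Ca$.

If $[b]$ and $[b']$ are small, the usual expansion of the Ricci tensor gives
$$|\mathrm{Ric}(h_t+b+b')-\mathrm{Ric}(h_t+b)-\mathrm{Ric}'_{h_t}(b')|\le C\rho^{-2}([b]+[b'])\,[b'] .$$
Every derivative of $\rho^{-\delta}$ carries a factor $\delta$, so
$$|\mathrm{Ric}'_{h_t}(\rho^{-\delta}k_t)-\rho^{-\delta}h_t|\le C\delta\rho^{-\delta}.$$
Together with (2.2), these estimates show that on $\{\rho\le\rho_0\}$
$$\mathrm{Ric}(\tilde g)=\mathrm{Ric}(g_t)+a\rho^{-\delta}B,\qquad |B-g_t|\le C(\delta+\rho_0^2+a). \tag{2.3}$$

Let $\mathcal C$ be the set of symmetric tensors whose trace-free part has norm less than $\varepsilon'$ times their trace, with respect to $g_t$. It is an open convex cone containing $g_t$. Choose $0<\kappa<\frac14$ so that all tensors within $2\kappa$ of $g_t$ lie in $\mathcal C$. Fix $\delta<4/s$ and $\rho_0$ so small that $|B-g_t|<\kappa$ for all small $a$. There are three regions to consider.

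*The region $\rho\ge\rho_0$, including the complement of $U$.* Here $\tilde g$ differs from $g$ by at most $C'a$ in $C^2$.

*The region $2t^{2/3}\le\rho\le\rho_0$.* Here $g_t=g$. Both terms in (2.3) lie in $\mathcal C$, and the second is positive definite. Hence $\mathrm{Ric}(\tilde g)\in\mathcal C$ and $\mathrm{Ric}(\tilde g)>(3-\varepsilon')g_t$.

*The region $\rho\le2t^{2/3}$.* With $a$ fixed, $a\rho^{-\delta}\to\infty$ uniformly as $t\to0$, while $\mathrm{Ric}(g_t)$ stays bounded. For small $t$, the tensor $a^{-1}\rho^\delta\,\mathrm{Ric}(\tilde g)$ is therefore within $2\kappa$ of $g_t$. The same two conclusions follow.

Since $\varepsilon'<\varepsilon$ and $|\tilde g-g_t|\le Ca$, the first two inequalities of (0.4) hold everywhere for $\tilde g$ once $a$, and then $t$, are small.

Finally, $\mathrm{vol}\{\rho\le r\}\le Cr^4$ and $\delta s<4$. Hence the last term of (2.3) has $L^s$-norm at most $C'a$. The region where $g_t$ is not $g$ has bounded $\mathrm{Ric}(g_t)$, and its volume tends to zero with $t$. So the last two inequalities of (0.4) persist as well, with the same $c_0$. ∎

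## 3. Almost Einstein toric orbifolds

We call a cycle $Z$ almost Einstein if $X(Z)$ is, and we write $b^+(Z)=b^+(X(Z))$. The three lemmas of this section translate Theorem 2.1 into operations on cycles.

**Lemma 3.1.** *Let $(v,v')$ be a corner of an almost Einstein cycle, with any choice of signs. Let $w_1,\dots,w_j$ be primitive vectors lying, in order, in the interior of the segment from $v$ to $v'$. Inserting them gives an almost Einstein cycle. The number $b^+$ is unchanged if $\det(v,v')>0$, and increases by $j$ if $\det(v,v')<0$.*

*Proof.* Let $u$ be the primitive vector in the direction of $v'-v$. Let $\ell_1,\dots,\ell_{j+1}$ be the lattice lengths of the pieces of the segment. Take $\tilde Y$ with collinear centres of these multiplicities.

The map $(1,0)\mapsto u$, $(0,1)\mapsto v$ sends the list (1.2) to $v,w_1,\dots,w_j,v'$. It induces a covering of tori with finite kernel $G$. Since the image vectors are primitive, $G$ meets each isotropy circle trivially. Thus $Y=\tilde Y/G$ is a planar instanton, and $X(Z)\#_PY$ is the orbifold of the new cycle. Theorem 2.1 applies.

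Up to orientation, $Y$ is the partial resolution of an affine toric surface defined by $j$ new rays. In the complex orientation its intersection form is negative definite of rank $j$. This orientation agrees with ours exactly when $\det(v,v')>0$. Rational intersection forms add under gluing along a lens space, which gives the last assertion. ∎

The freedom of sign is essential. A corner can be subdivided along the segment from $v$ to $v'$ or along the segment from $v$ to $-v'$, and we will alternate between the two.

**Lemma 3.2.** *Let $v_1,\dots,v_N,-v_1,\dots,-v_N$ be primitive vectors which lie in clockwise order on the boundary of a convex polygon and include all its vertices. Then $Z=(v_1,\dots,v_N)$ is almost Einstein, and $b^+(Z)=N-2$.*

*Proof.* Apply Theorem 1.1 to the vertices, and insert the remaining vectors by Lemma 3.1. The vectors $v_1,\dots,v_N$ turn clockwise through an angle less than $\pi$. So the complement of one fixed point is a partial resolution with the reversed orientation, and its intersection form is positive definite. ∎

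A *T-cycle* is a cycle all of whose corners are T-corners. Given one, subdivide each corner $(v,T_u^dv)$ at the points $T_u^iv$, $0<i<d$, and replace each remaining singular point by its rational ball. This gives a smooth closed manifold $M(Z)$.

**Lemma 3.3.** *Let $Z$ be an almost Einstein T-cycle. Then $M(Z)$ is almost Einstein, $b^+(M(Z))=b^+(Z)$, and $\chi(M(Z))$ is the sum of the weights. Moreover,*
$$m(Z):=(2\chi+3\tau)(M(Z))=6\,(b^+(Z)+1)-\chi(M(Z)). \tag{3.1}$$

*Proof.* The points $T_u^iv$ are primitive and lie on the segment from $v$ to $T_u^dv$. Also $\det(v,T_u^dv)=dn^2>0$. We may therefore apply Lemma 3.1 without changing $b^+$, and then apply Theorem 2.1 at each Wahl singularity. The second operation does not change rational homology. This gives $\chi$ and $b_1=0$, and (3.1) follows from $\chi=2+b^++b^-$. ∎

## 4. Filling out the Hitchin–Thorpe range

Our goal in this section is the following statement.

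**Theorem 4.1.** *Let $p\ge0$ and $1\le m\le4p+3$, with $(p,m)\ne(0,3),(1,1)$. Then there is an almost Einstein T-cycle $Z$ with $b^+(Z)=p$ and $m(Z)=m$.*

Write $\alpha=T_{(1,0)}$ and $\beta=T_{(0,1)}$, so that
$$\alpha(x,y)=(x-y,y),\qquad \beta(x,y)=(x,y+x).$$
The construction rests on the identities
$$\alpha^2\,T_{(1,1)}^2\,\beta^2=-I,\qquad \alpha\,T_{(1,2)}\,\beta^4=-I . \tag{4.1}$$
They are checked by applying both sides to $(x,1)$, and are familiar as splittings of the Kodaira fibre $I_0^*$. We use four kinds of T-corner.

**(V)** From $(x,y)$ to $(x,y+dx)$, where $x>0$. This is given by $\beta^d$, and has weight $d$.

**(H)** From $(x,1)$ to $(x-d,1)$. This is given by $\alpha^d$, and has weight $d$ and height $1$.

**(B)** From $(z,1)$ to $(z+\ell,1)$, where $\ell=1,2,4$. These are given by $T_{(2z+1,2)}$, $T_{(z+1,1)}^2$ and $T_{(z+2,1)}$ respectively. The weights are $1,2,1$ and the heights are $1,1,2$.

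**(S)** From $\big(x,\,1+x(t+4/e)\big)$ to $\big(x+e,\,1+(x+e)t\big)$, where $e\in\{1,2\}$ and $t\in\mathbb Z$. We call this a *step* of length $e$. Its weight is $e$. For $t=0$ this follows from (4.1), and the general case follows by applying $\beta^t$.

Let $\bar v$ be the reflection of $v$ in the $x$-axis. If $(v,v')$ is a T-corner, then its *mirror image* $(\bar v',\bar v)$ is a T-corner of the same weight and height. Mirror images of steps will also be called steps.

**a. Straight cycles.** Let $\ell_1,\dots,\ell_\nu\in\{1,2,4\}$, and let $L$ be their sum. Define
$$Z(\ell_1,\dots,\ell_\nu)=\big((0,1),\ (\ell_1,1),\ (\ell_1+\ell_2,1),\ \dots,\ (L,1)\big).$$
Lemma 3.2 applies, the polygon being a parallelogram. There are $\nu$ corners of type (B), and one corner of type (H) and weight $L$. For each corner of type (B), the weight plus $\ell$ equals $6-4/\ell$. By (3.1),
$$b^+=\nu-1,\qquad m=\sum 4/\ell_i . \tag{4.2}$$

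If $L>2$, we can modify the last corner. First insert $(2,1)$ on the segment from $(L,1)$ to $(0,1)$. Then insert $(1,0)$ on the segment from $(2,1)$ to $(0,-1)$. The two corners at $(1,0)$ have determinant $\pm1$, so the total weight is unchanged. By Lemma 3.1 and (3.1), this *flip* increases $b^+$ by $1$ and $m$ by $6$.

Straight cycles have $m>b^+$. We now show how to increase $b^+$ while keeping $m$ fixed.

**b. The staircase.** Fix $\ell_1,\dots,\ell_\nu$ as above, and suppose that $L=2\xi$ is even.

**Lemma 4.2.** *Suppose an almost Einstein cycle has a corner from $(x,-y)$ to $(x,y)$, where $x\ge\xi$, $x\equiv\xi\pmod 2$, $y\ge1$ and $y\equiv1\pmod x$. If $x>\xi$, suppose also that $y\ge(x-1)^2$. Then repeated use of Lemma 3.1 subdivides this corner into three consecutive chains:*

1. *corners* (V) *and steps of length two, leading from $(x,-y)$ to $(\xi,-1)$;*
2. *corners* (B) *of lengths $\ell_1,\dots,\ell_\nu$, leading from $(-\xi,1)$ to $(\xi,1)$;*
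3. *the mirror image of the first chain, leading from $(\xi,1)$ to $(x,y)$.*

*There are $x-\xi$ steps in all, and $b^+$ increases by $x-\xi+\nu-1$.*

*Proof.* We use induction on $x$. Put $y'=1$ if $x=\xi$, and $y'=(x-1)^2$ otherwise. Then $y'\equiv1\pmod x$. If $y'<y$, insert $(x,\pm y')$ on the vertical segment. This splits off two corners (V) and does not change $b^+$.

Now regard the corner from $(x,-y')$ to $(x,y')$ as the horizontal segment from $(x,-y')$ to $(-x,-y')$. Its determinant is negative.

If $x=\xi$, subdivide this segment into pieces of lengths $\ell_1,\dots,\ell_\nu$. This increases $b^+$ by $\nu-1$.

If $x>\xi$, insert $(x-2,-y')$ and $(2-x,-y')$. These are primitive because $y'=1+x(x-2)$, and $b^+$ increases by $2$. The corner from $(x-2,y')$ to $(x,y')$ is a step with $t=x-2$, and the other outer corner is its mirror image. The middle corner runs from $(x-2,-y')$ to $(x-2,y')$. Since $y'\equiv1\pmod{x-2}$ and $y'\ge(x-3)^2$, the inductive hypothesis applies to it. ∎

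**c. Parabolic cycles.** We need a convex polygon with a corner to which Lemma 4.2 applies, and whose other corners are T-corners. Let $\lambda=\xi+2c$ with $c\ge1$. There are two cases.

- In the *even case*, put $K=\lambda$.
- In the *odd case*, which we use only when $\xi=2$ and $\lambda\ge6$, put $K=\lambda+3$.

Define
$$U_x=\big(x,\ 1+x(K-x)\big).$$
Let $x_0$ be the least integer $x\ge\xi$ with $x\equiv\xi\pmod2$ and $2x+2\ge K$. In both cases $x_0\le\lambda-2$. In the even case consider the cycle
$$U_{x_0},\ U_{x_0+2},\ \dots,\ U_\lambda,\ \ \bar U_\lambda,\ \dots,\ \bar U_{x_0+2},\ \bar U_{x_0}. \tag{4.3}$$
In the odd case take the same cycle, but replace $U_\lambda$ by the two vectors
$$(\lambda-1,\ \lambda),\qquad(\lambda,\ 1-3\lambda), \tag{4.4}$$
leaving $\bar U_\lambda=(\lambda,-1-3\lambda)$ as it is.

**Proposition 4.3.** *This cycle can be subdivided into an almost Einstein T-cycle with*
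$$b^+=\nu-1+S,\qquad m=\sum4/\ell_i,$$
*where $S=2c$ in the even case and $S=2c+1$ in the odd case.*

*Proof.* We first check convexity. The edge from $-\bar U_{x_0}$ to $U_{x_0}$ points horizontally to the right. The edge from $U_x$ to $U_{x+2}$ has slope $K-2x-2$. These slopes decrease, and they are nonpositive by the choice of $x_0$. In the odd case the two new edges have slopes $9-4\lambda$ and $1-4\lambda$. These are negative, and smaller than the preceding slopes, which are at least $9-\lambda$.

Next comes an edge pointing vertically down. After it, the edges joining the $\bar U_x$ continue to turn clockwise, up to the edge from $\bar U_{x_0}$ to $-U_{x_0}$, which points horizontally to the left. The direction thus turns monotonically through $\pi$, and Lemma 3.2 applies.

The corner ending at $\bar U_\lambda$ will be called the *tip*. In the even case it runs from $(\lambda,1)$ to $\pm(-\lambda,1)$, so it is of type (H) and weight $2\lambda$. In the odd case it is the image of this corner under $\beta^{-3}$. The other corners between consecutive entries of the list are steps. In particular, $U_{\lambda-2}$ and the two vectors (4.4) have the form $(x,1+xt)$ with $t=5,1,-3$, so they are joined by steps of length one. By Lemma 3.2, $b^+$ equals the number of these steps.

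It remains to treat the corner from $\bar U_{x_0}$ to $U_{x_0}$. If $x_0>\xi$, the minimality of $x_0$ gives $2x_0-2<K$. Hence
$$1+x_0(K-x_0)\ \ge\ 1+x_0(x_0-2)=(x_0-1)^2 .$$
Thus Lemma 4.2 applies. The result is an almost Einstein T-cycle with $S$ steps and $b^+=\nu-1+S$.

To add up the weights, call the chain from $(\xi,1)$ to the tip the *upper half*, and the chain from the tip to $(\xi,-1)$ the *lower half*. Each vector of the upper half has the form $(x,1+xt)$, starting with $t=0$. A corner (V) of weight $d$ raises $t$ by $d$, and a step of length $e$ lowers it by $4/e$. The same holds for the mirror image of the lower half. At the tip, the two values of $t$ are $0,0$ in the even case and $-3,3$ in the odd case.

It follows that the corners (V) have total weight $\sum 4/e$, summed over all steps. The steps have total weight $\sum e$, and the tip has weight $2\lambda=L+\sum e$. Since $4/e+2e=6$ for $e=1,2$, the total weight exceeds that of $Z(\ell_1,\dots,\ell_\nu)$ by $6S$. Now use (3.1) and (4.2). ∎

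*Proof of Theorem 4.1.* There are five cases.

*Case 1: $p+1\le m\le4p+2$.* Write $m-(p+1)=3i+j$ with $j\in\{0,1,2\}$. Then $i+j\le p+1$. Take the straight cycle with $\nu=p+1$ whose lengths are $i$ ones, $j$ twos, and otherwise fours.

*Case 2: $m=4p+3$ and $p\ge1$.* Take $Z(4,1,\dots,1)$ with $\nu=p$, and flip it.

*Case 3: $2\le m\le p$, or $m=1$ with $p\ge2$ even.* The list $(4,\dots,4)$ with $\nu=m$ has $\sum4/\ell_i=m$. For $m\ge2$, so does the list $(4,\dots,4,2)$ with $\nu=m-1$. Choose the list with $\nu\equiv p+1\pmod2$, and use the even case of Proposition 4.3 with $2c=p+1-\nu$.

*Case 4: $m=1$ with $p\ge5$ odd.* Use the odd case of Proposition 4.3 with $\nu=1$, $\ell_1=4$ and $\lambda=p+1$.

*Case 5: $m=1$ and $p=3$.* Take the cycle
$$(-1,8),\ (1,8),\ (3,8),\ (5,8),\ (7,8). \tag{4.5}$$
By Lemma 3.2 it is almost Einstein, with $b^+=3$. Its corners are given by $\beta^{16}$, $T_{(1,4)}$, $T_{(1,2)}^4$, $T_{(3,4)}$ and $\alpha$. Hence $\chi=23$ and $m=1$. ∎

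## 5. The diffeomorphism type

So far we know only the Betti numbers of our manifolds. In this section we prove:

**Theorem 5.1.** *For each cycle $Z$ used in the proof of Theorem 4.1, the manifold $M(Z)$ is standard.*

We use the language of almost toric fibrations, for which we refer to Symington [Sy] and Evans [Ev]. Only their smooth topology is needed. Related normal forms for genus-one monodromy were obtained by Hayano [Ha].

A *word* consists of a primitive vector $v_0$ and twists $T_{u_1},\dots,T_{u_N}$, called its letters, such that the vectors $v_j=T_{u_j}v_{j-1}$ satisfy $v_N=\pm v_0$. Letters are listed in the order in which they act. The *height* of the $j$-th letter is $|\det(v_{j-1},u_j)|$, and it may be zero.

A word determines a closed manifold. Take the genus-one Lefschetz fibration over a disc with vanishing cycles $u_j$. Its boundary monodromy preserves $\pm v_0$, so we can fill each boundary fibre by a solid torus with this meridian. We use three standard facts.

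1. If the word lists the twists of a T-cycle $Z$, this manifold is $M(Z)$. Indeed, the rational ball of a corner $(v,T_uv)$, or the four-ball when the height is one, fibres over the corner with a single nodal fibre of vanishing cycle $u$. Near the boundary of the ball this is the toric fibration ([Sy], [Ev]).
2. Inserting a letter of height zero blows up a point ([Sy], [Ev]).
3. The manifold is unchanged by cyclic permutation of the word and by Hurwitz moves. These operations only change the base point and the vanishing paths of the Lefschetz fibration (see [Ka]).

Hurwitz moves let us carry a letter $T$ past an adjacent string of letters, keeping the total product fixed, in two ways.

**(I)** Leave the string unchanged, and conjugate $T$ by the product of the string or its inverse. The height of $T$ is preserved.

**(II)** Leave $T$ unchanged, and conjugate the letters of the string by $T^{\pm1}$. The vectors $v_j$ along the string are moved by $T^{\pm1}$, and the heights in the string are preserved.

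Call a word *reduced* if its heights are at most one and not all zero. Deleting the letters of height zero from a reduced word leaves a cycle whose corners have determinant $\pm1$. By Theorem 1.2 and facts 1 and 2, the manifold of a reduced word is standard. It therefore suffices to reduce each of our words.

**Lemma 5.2.** *The word of a straight cycle, flipped or not, can be reduced.*

*Proof.* The only letters of height greater than one belong to corners (B) with $\ell=4$. The corner (H) supplies at least one letter $\alpha$ for each of these. By (II), place one $\alpha$ immediately before each such corner. The corners (B) are translated along the line $y=1$, and each $\alpha$ still has height one.

Each such pair acts by $(z+1,1)\mapsto(z,1)\mapsto-(z+4,1)$, its second letter being $T_{(z+2,1)}$. Carry $\alpha$ past this letter by (I). Then $T_{(z+2,1)}$ acts on $(z+1,1)$, and has height one. ∎

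Call either of the six-letter strings in (4.1), or the mirror image of one, a *block*.

**Lemma 5.3.** *Whatever primitive vector a block acts on, Hurwitz moves within the block make all its heights at most one.*

*Proof.* The product of a block is central, so (I) permutes its letters cyclically without changing them. Carry the first letter $T$ to the end by (II), and bring it back by (I). This conjugates the whole block by $T^{-1}$. The letters include $\alpha$ and $\beta$, which generate $SL_2(\mathbb Z)$. Hence a block is Hurwitz equivalent to each of its conjugates.

We may therefore compute heights as if the block acted on $(0,1)$. Then the letters $\beta$ have height zero, and all the other letters have height one. ∎

*Proof of Theorem 5.1.* Cases 1 and 2 are covered by Lemma 5.2.

Consider a parabolic cycle. Carrying $\beta$ past a step by (II) only changes the parameter $t$ of that step. In the odd case, first carry three letters $\beta$ from the lower half across the tip into the upper half, by (II). In both cases the tip is now $\alpha^{2\lambda}$, and both halves have $t=0$ at the tip.

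The upper half then contains exactly $4/e$ letters $\beta$ for each of its steps of length $e$. By (II), place them immediately before that step. The upper half becomes a succession of strings
$$(x,1)\ \longmapsto\ (x,1+4x/e)\ \longmapsto\ -(x+e,1).$$
By (4.1), each string has product $-\alpha^{-e}$, which commutes with $\alpha$. So by (I) we can carry letters $\alpha$ back from the tip unchanged, and place $e$ of them after each string. This turns each string into a block. Do the mirror image of this on the lower half.

Exactly $2\xi=L$ letters $\alpha$ remain at the tip. Up to the change of basis $\alpha^\xi$, we now have the word of $Z(\ell_1,\dots,\ell_\nu)$ with $S$ blocks inserted. Since blocks have central product, (I) lets us gather them at the end without altering the other letters. Lemmas 5.2 and 5.3 reduce the resulting word.

Finally, consider (4.5). Its sixteen letters $\beta$ have height one, and lead from $(-1,8)$ to $(-1,-8)$. We use only (I) and cyclic permutation.

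Carry one $\beta$ forward past $T_{(1,4)}$ and the four letters $T_{(1,2)}$. This string now starts at $(-1,-7)$, and has heights $3,1,1,1,1$. Carry two more past $T_{(1,4)}$ alone. It now acts on $(-1,-5)$, with height one.

At the other end, carry three letters $\beta$ backward past $\alpha$ and $T_{(3,4)}$. Then $\alpha$ takes $(4,5)$ to $(-1,5)$, and $T_{(3,4)}$ has height $|\det((4,5),(3,4))|=1$. Carry four more backward past $\alpha$ alone. It now ends at $(-1,1)$, with height one. We have used ten of the sixteen letters, and the word is reduced. ∎

## 6. Proofs of the main results, and examples

*Proof of Theorem A.* Consider $M_{p,q}$. Reversing the orientation if necessary, we assume $q\ge p$. Put $m=4+5p-q$, which is at least $1$ by (0.3).

Suppose $q>p$, so that $m\le4p+3$. The two pairs excluded from Theorem 4.1 correspond to $M_{0,1}$ and $M_{1,8}$. These carry the Fubini–Study metric and a positive Kähler–Einstein metric [TY]. In all other cases, Theorem 4.1, Lemma 3.3 and Theorem 5.1 give an almost Einstein standard manifold with $b^+=p$ and $b^-=q$. Its signature is nonzero, so it is diffeomorphic to $M_{p,q}$.

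It remains to treat signature zero. For $k\ge1$, Lemmas 3.2 and 3.1 show that the cycle
$$(0,1),\ (1,1),\ \dots,\ (k+1,1),\ (k,1),\ \dots,\ (1,1)$$
is almost Einstein. Its corners have determinant $\pm1$, and all its self-intersection numbers are even. By Theorem 1.2 it gives $k(S^2\times S^2)$.

For $p\ge2$, consider instead
$$(0,1),\ (1,0),\ (2,1),\ (3,1),\ \dots,\ (p+1,1),\ (p,1),\ \dots,\ (2,1),\ (1,0).$$
It is almost Einstein by the same lemmas, since $(1,0)$ is the midpoint of $(0,-1)$ and $(2,1)$. It has $2p+2$ corners, all of determinant $\pm1$. It is symmetric under reversal, so $\tau=0$. The spheres labelled $(2,1)$ have odd self-intersection. Hence it gives $M_{p,p}$.

Finally, $M_{1,1}$ carries the Page metric [Pa], and $S^4$ carries the round metric. ∎

*Proof of Corollary B.* By (0.1), (iii) implies (ii), and (ii) implies (i). By (0.2) and the theorem of Lichnerowicz, (i) implies (iv), the conditions in (iv) being invariant under homeomorphism.

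Assume (iv). By Donaldson's theorem [Do] and the classification of indefinite unimodular forms, the intersection form of $M$ is that of some $k(S^2\times S^2)$ or $M_{p,q}$. By Freedman's theorem [Fr], $M$ is homeomorphic to that manifold. Theorem A now gives (iii). ∎

*Proof of Corollary C.* If (0.3) holds, we use Theorem A. If it fails, (0.1) and (0.2) show that the infimum is at least $1/\sqrt{12}$.

For the opposite inequality we use a theorem of Hoelzel [Ho]. It states that a curvature condition given by an open convex $O(4)$-invariant cone is preserved under connected sums, provided the cone contains the curvature tensor of $S^3\times\mathbb R$. On this cylinder $|E|=R/\sqrt{12}$. So the theorem applies to the condition $|E|<\varepsilon R$ for every $\varepsilon>1/\sqrt{12}$, and $\mathbb{CP}^2$ satisfies this condition. ∎

*Example.* The first new manifold on the extremal line $q=5p+3$ is $M_{2,13}$. It comes from the cycle
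$$(2,5),\ (4,1),\ (4,-1),\ (2,-5).$$
This is an Einstein orbifold with $b^+=2$, whose singular points have orders $18,8,18,20$. The weights are $2,8,2,5$, and their sum is $17=\chi(M_{2,13})$.

*Example.* For $M_{5,28}$ we start from the Einstein orbifold
$$(4,21),\ (5,6),\ (6,-17),\ (6,-19),\ (4,-21),$$
which has $b^+=3$. Its first four corners have weights $1,1,12,2$. In the last corner the staircase inserts
$$(4,-9),\ (2,-9),\ (2,-1),\ (2,1),\ (2,9),\ (4,9).$$
This raises $b^+$ to $5$ and produces corners of weights $3,2,4,1,4,2,3$. The total weight is $35=\chi(M_{5,28})$.

*Remark.* By (0.2), each $M_{p,5p+3}$ has a metric of positive Ricci curvature with $\int|W^+|^2dv<8\pi^2$. Thus the self-dual Weyl energy does not bound $b^+$, even when $\mathrm{Ric}>0$.
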